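# TAMENESS OF THE ENDS OF THE MODULI SPACE OF ANTI-SELF-DUAL CONNECTIONS

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $X$ be a closed, connected, oriented four-manifold with Riemannian metric $g$, let $G$ be a compact Lie group, and let $P$ be a principal $G$ bundle over $X$. We write $M$ for the moduli space of anti-self-dual connections on $P$, $M^*$ for its irreducible part, and $\overline M$ for its Uhlenbeck compactification. The $L^2$ norm on one-forms assigns lengths to paths in $M$. This article concerns the resulting geometry at the ends of $M$, when no transversality is assumed.

**(a) Main results.** Groisser and Parker [G-P87], [G-P89] and Donaldson [D90] conjectured that the moduli space has finite volume and diameter in the $L^2$ metric. We prove this for every real-analytic metric, with no restriction on $G$, on $P$, or on the topology of $X$.

**Theorem 1.1.** *Let $(X,g)$ be real-analytic and let $S$ be $M$ or $M^*$. Then $S$ has finitely many connected components, and each has finite diameter in the $L^2$ path metric. For every $d$, the set of points at which $S$ has dimension $d$ has finite $d$-dimensional Hausdorff measure. In particular, the manifold of regular irreducible points has finite Riemannian volume.*

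Donaldson also conjectured that the metric completion of the moduli space is its Uhlenbeck compactification [D89]. Let $\overline S$ be the closure of $S$ in $\overline M$. A *branch* of $S$ at $\xi\in\overline S$ is an element of $\varprojlim\pi_0(S\cap U)$, where $U$ runs over the neighbourhoods of $\xi$. The completion differs from $\overline S$ only in that it separates branches.

**Theorem 1.2.** *Under the hypotheses of Theorem 1.1, the $L^2$ completion $\widehat S$ of $S$ is compact. The identity extends to a continuous surjection $\widehat S\to\overline S$, whose fibre over $\xi$ is the finite set of branches at $\xi$. Thus this map is a homeomorphism if and only if there is exactly one branch at every point.*

Both results rest on the following structure theorem.

**Theorem 1.3.** *Let $(X,g)$ be real-analytic. Finitely many Wilson loops and moments of the energy density define a topological embedding of $\overline M$ in a Euclidean space, under which $\overline M$, $M$ and $M^*$ are definable in an o-minimal structure. In particular, $\overline M$ is homeomorphic to a finite simplicial complex in which $M$ and $M^*$ are unions of open simplices.*

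Every closed smooth four-manifold has a real-analytic structure, and the analytic metrics are $C^\infty$ dense. Every Einstein metric is analytic in harmonic coordinates [DT-K]. A conformal change leaves $M$ unchanged and replaces the $L^2$ norm by an equivalent one, so it is enough that the conformal class contain an analytic metric. We make no assertion about other $C^\infty$ metrics.

**(b) History.** Groisser and Parker treated charge one over definite manifolds [G-P89]. Feehan [F95] proved finiteness of volume and diameter in all charges for generic metrics on simply-connected manifolds, provided either that $G=\mathrm{SU}(2)$ or $\mathrm{SO}(3)$ and $b^+=0$, or that $G=\mathrm{SO}(3)$ and $w_2(P)\neq0$. He announced the identification of the completion under the same hypotheses; the general statement is recorded as conjectural in [F15, Remark 3.20]. Related estimates are due to Peng [Pe]. Those hypotheses remove all obstructions to gluing. In general, an end is the zero set of an obstruction map, and upper bounds for the differential of the gluing map say nothing about the size of that zero set.

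The passage through a long neck resembles the transition map of a vector field at a resonant saddle. The expansions of such maps contain logarithms and can diverge [Tr]. Ilyashenko proved their quasi-analyticity by a Phragmén–Lindelöf argument [I]. Kaiser, Rolin and Speissegger proved o-minimality in the non-resonant case [K-R-S], and one-variable algebras with logarithms are constructed in [G-K-S]. Yin's notes [Y] treat harmonic spheres with a single neck, by matching boundary values and applying Weierstrass preparation in a quasi-analytic class. The proof of uniform bounds for limit cycles in [O] analyses an escaping sequence of isolated solutions scale by scale, as we do. We use none of these results.

**(c) Outline and strategy.**

*(i) Functions of the neck lengths.* The linearised equation on a neck has integer spectrum. Consequently, when the neck length $T$ is replaced by $T+2\pi ij$, the $n$-th term of the perturbation series is a polynomial of degree at most $n$ in $j$. In Chapter 3 we call functions with this property *admissible*, and we prove that they generate an o-minimal structure, for any number of necks. The combination of Weierstrass division and valuation theory follows the pattern of [D-vdD] and [vdD-M-M]. The main point is that admissible functions have Gevrey expansions. This makes them quasi-analytic along very thin complex neighbourhoods of curves, and such curves can be built by induction.

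*(ii) Models for the ends.* In Chapter 4 we cover the moduli space by finitely many zero sets of admissible functions, and we bound the $L^2$ metric on them. Chapter 5 assembles these charts and proves the three theorems.

## 2. Preliminaries

We follow the conventions of [D-K], regard $G$ as a group of orthogonal matrices, and write $H^m$ for $L^2$ Sobolev spaces. A connection is irreducible if its stabiliser is the centre of $G$, and regular if $H^2_A=0$. The energy density of an anti-self-dual connection is $|F_A|^2dV=\pm\mathrm{tr}(F_A\wedge F_A)$.

Let $E_0$ be the energy of the points of $M$. Let $M^{\le}$ be the union of the moduli spaces of all $G$ bundles with energy at most $E_0$. Fix $\varepsilon_0>0$ smaller than the energy of every non-flat anti-self-dual connection over $S^4$. A point of $\overline M$ is a pair $([A],\mu)$, where $[A]\in M^\le$ and $\mu$ is a finite sum of atoms, each of mass greater than $\varepsilon_0$. Its *energy measure* is $|F_A|^2dV+\mu$. The space $\overline M$ is compact and metrisable [D-K, §4.4].

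Put $D_2([A],[B])=\inf_u\|A-u(B)\|_{L^2}$. By approximation, the infimum is unchanged if Lipschitz gauge transformations $u$ are allowed. The *length* of a continuous path in $M$ is its length with respect to $D_2$. For $S\subset M$, let $d_S$ be the infimum of the lengths of paths in $S$. This is the $L^2$ path metric. The next lemma shows that lengths and Hausdorff measures on the regular irreducible locus are the Riemannian ones.

**Lemma 2.1.** *Fix an anti-self-dual connection $A$. If $A+a$ is anti-self-dual, $d_A^*a=0$ and $a\to0$ in $C^\infty$, then $D_2([A],[A+a])=(1+o(1))\|a\|_{L^2}$.*

*Proof.* Let $\delta=\|a\|_{L^2}$. Elliptic estimates give $\|a\|_{C^0}\le C\delta$. Suppose that $b=u(A+a)-A$ has $\|b\|_{L^2}\le\delta$. Since $bu=ua-d_Au$, we have $\|d_Au\|_{L^2}\le2\delta$. Hence $u=\gamma+\chi$, where $\gamma$ is a parallel endomorphism and $\|\chi\|_{H^1}\le C\delta$. As $\gamma a$ is orthogonal to $d_A\chi$,
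$$\|b\|\ge\|\gamma a-d_A\chi\|-C\delta^2\ge\|\gamma a\|-C\delta^2\ge\delta-C\delta^2.\qquad\square$$

The following is essentially contained in [D89].

**Lemma 2.2.** *The inclusion $(M,d_M)\to\overline M$ is uniformly continuous.*

*Proof.* For a smooth function $\psi$, the change in $\int\psi|F|^2$ from $A$ to $A+a$ is $\pm2\int d\psi\wedge\mathrm{tr}(a\wedge F_A)+O(\delta^2)$. By Lemma 2.1, this integral is therefore Lipschitz with respect to $d_M$.

Suppose that $d_M(A^\nu,B^\nu)\to0$ and that both sequences converge in $\overline M$. The limits then have the same energy measure. Gauge transformations nearly realising $D_2(A^\nu,B^\nu)$ are locally bounded in $H^1$ away from the atoms, and a weak limit identifies the two limiting connections. So the limits coincide, and compactness gives the result. $\square$

We use the standard properties of o-minimal structures: $C^1$ cell decomposition, with its uniformity in definable families, definable choice, and triangulation [vdD]. A bounded definable set of dimension at most $d$ has finite $d$-dimensional Hausdorff measure [Y-C]. We shall verify o-minimality by Lion's criterion, which rests on Wilkie's theorem of the complement [W].

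**Theorem 2.3** [L]. *For each $n$, let $\mathfrak F_n$ be an algebra of real-analytic functions on $\mathbb R^n$ containing the polynomials. Suppose that the family is closed under partial differentiation, composition on the right with affine maps, and inversion of nowhere vanishing functions. Suppose that every system of $n$ equations in $\mathfrak F_n$ has finitely many non-degenerate solutions. Then all these functions are definable in one o-minimal expansion of the real field.*

## 3. Admissible functions

This Chapter does not involve gauge theory.

**3.1. Definitions and Gevrey expansions.** For $R\ge1$ and $0<\delta<1$, let
$$\Omega(R,\delta)=\{T\in\mathbb C:\ \mathrm{Re}\,T>R,\ |\mathrm{Im}\,T|<e^{\delta\,\mathrm{Re}\,T}\}.$$
A *domain* is a set $\Omega(R,\delta)^p\times B$, where $B$ is a ball about $0$ in a complexified real Banach space. We call $T=(T_1,\dots,T_p)$ the *large* variables and $z\in B$ the *small* variables. Maps may take values in complexified Banach spaces.

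**Definition 3.1.** A *presentation* on a domain $\mathcal D$ is a bounded holomorphic map $F=\sum_nF_n(T,z)\zeta^n$ on $\{|\zeta|<\rho\}\times\mathcal D$, for some $\rho>1$, which is real at real points and has the following property. For each $(T,z)$, the function
$$j\longmapsto F_n(T+2\pi ij,z),\qquad j\in\mathbb Z^p,$$
agrees, where it is defined, with a polynomial of total degree at most $n$. The map $F(1,\cdot)$ is then called *admissible*. A family is *uniformly admissible* if its members have presentations with the same $\mathcal D$ and $\rho$; no common bound is required.

Bounded holomorphic functions of $(e^{-T},z)$ which are real at real points are admissible. So is $T_ie^{-T_i}$, with presentation $\zeta T_ie^{-T_i}$. Presentations are preserved by sums, products and bounded pointwise limits. They are also preserved when one is substituted for the small variable of another: expand about the inner term $F_0$, which does not depend on $j$.

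After shrinking the domain, we may differentiate, or replace $(T,z)$ by $(T,z)+u$ with new small variables $u$. Near a finite real value of $T_i$, we may treat $T_i$ as a small variable.

**Lemma 3.2.** *Let $f(T',T'',z,u)$ be admissible, where $T'=(T_1,\dots,T_r)$ and $u\in\mathbb C^l$. Let $m=\lceil2/\delta\rceil$ and*
$$\mathbf X=(e^{-T_i/m},\,T_ie^{-T_i/m},\,u)_{i\le r}.$$
*There is a uniformly admissible family $f_\mu(T'',z)$ such that, for all $N\ge0$,*
$$|f_\mu|\le C\big(C(|\mu|+1)^2\big)^{|\mu|},\qquad\Big|f-\sum_{|\mu|<N}f_\mu\mathbf X^\mu\Big|\le C\big(C(N+1)^2|\mathbf X|\big)^N.\tag{3.1}$$
*Only monomials containing integral powers of the $e^{-T_i}$ occur.*

*Proof.* We have $|F_n|\le C\rho^{-n}$. Put $\xi_i=e^{-T_i/m}$ and suppose $0<|\xi_i|<c(n+1)^{-2}$, with $c$ small. Then $F_n=P_n(e^{-T'};T')$, where $P_n(\,\cdot\,;L)$ is a polynomial of degree at most $n$ in $L$. By interpolation it is unique and depends holomorphically on all the other variables.

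In the variable $L_i$, it is bounded by $C\rho^{-n}$ on a grid of spacing $2\pi$ in a vertical segment of half-length $\ell\ge\frac12|\xi_i|^{-2}$. Markov's inequality, $\sup|P'|\le n^2\ell^{-1}\sup|P|$, shows that the supremum on the segment is at most twice the maximum on the grid. The disc $|L_i|\le|\xi_i|^{-1}$ lies within $2|\xi_i|^{-1}$ of the segment. By Markov's inequality and Taylor's formula, passing to this disc costs a factor of at most $\exp(4n^2|\xi_i|)$.

Thus $Q_n(\xi,\eta)=P_n(\xi^m;\eta/\xi)$ is bounded by $C\rho^{-n}$ for $|\eta_i|<1$, and it extends holomorphically across $\xi_i=0$. It is invariant when $(\xi_i,\eta_i)$ is multiplied by an $m$-th root of unity, which gives the last assertion.

The Taylor coefficients of $Q_n$ in $\mathbf X=(\xi,\eta,u)$ are bounded by $C\rho^{-n}(C(n+1)^2)^{|\mu|}$. The difference between $F_n$ and the terms of degree less than $N$ is at most $C\rho^{-n}(C(n+1)^2|\mathbf X|)^N$. This follows from Cauchy's estimates if $|\mathbf X|<\frac c2(n+1)^{-2}$, and otherwise by estimating $F_n$ and the terms separately. Summing over $n$ gives (3.1). Inserting $\zeta^n$ in the sum gives presentations of the $f_\mu$, with any fixed radius smaller than $\rho$. $\square$

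Take $r=p$ and $N=1$. We see that $f$ has a uniform limit $f(\infty,\cdot)$ as all $\mathrm{Re}\,T_i\to\infty$ in $\Omega(R,\delta/4)$. The same holds for its presentation, after decreasing $\rho$.

**Lemma 3.3.** *Let $\Psi(T,z,u)$ be admissible, with $u$ in a Banach space. Suppose that $\Psi(\infty,0,0)=0$ and that $D_u\Psi(\infty,0,0)$ is invertible. Then on a smaller domain the equation $\Psi=0$ has a unique small solution $u(T,z)$, and this solution is admissible.*

*Proof.* If $F$ is a presentation of $\Psi$, so is $\widetilde F=F-F(\zeta,\infty,\cdot)+F(1,\infty,\cdot)$. It converges to $\Psi(\infty,\cdot)$ uniformly in $\zeta$. Hence the iteration $u\mapsto u-D_u\Psi(\infty,0,0)^{-1}\widetilde F(\zeta,T,z,u)$ converges uniformly on a smaller domain. Each iterate is a presentation. $\square$

By a *box* we mean a set $[R,\infty)^p\times[-r,r]^q$ contained in the domain under consideration. The rest of this Chapter proves the following.

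**Theorem 3.4.** *The restrictions to boxes of all scalar admissible functions of finitely many variables are definable in one o-minimal structure.*

**3.2. Rays.** Let $\mathbb R^*$ be the ultrapower of $\mathbb R$ by a non-principal ultrafilter on $\mathbb N$. An element $h$ is represented by a sequence $h^\nu$, and "almost all $\nu$" refers to the ultrafilter. We write $\mathrm{st}\,h\in\mathbb R\cup\{\infty\}$ for the standard part, $h\ll h'$ if $h/h'$ is infinitesimal, and $h\asymp h'$ if both ratios are finite. All subrings of $\mathbb R^*$ are assumed to contain $\mathbb R$.

The *rank* of a subfield $K$ is the dimension of $\mathbb Q\otimes(K^\times/\!\asymp)$. A simple extension raises the rank by at most one. A field $K\ne\mathbb R$ of finite rank has a *top element* $H>0$, meaning that every element of $K$ is bounded by a power of $H$. We call $\tau>0$ *dominant* for a subring $O$ if $\log(2+|h|)\ll\tau$ for all $h\in O$.

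**Definition 3.5.** Let $S\subset\mathbb R^*\setminus\{0\}$ be finite, let $\tau>0$ have a positive integral power in $S$, and let $\epsilon>0$ be real. An *$(S,\tau,\epsilon)$-ray* assigns, for almost all $\nu$, a real-analytic function $h(s)$ on $[0,\infty)$ to each $h\in S$, with $h(0)=h^\nu$. These functions must satisfy all the real polynomial relations among the elements of $S$, and the following conditions.

(a) $\tau(s)\ge e^{cs}$ for some $c>0$ and all large $s$.

(b) For every $\eta>0$ and all large $s$, the functions extend holomorphically to the disc with centre $s$ and radius $\tau^*(s)^{-\eta}$, where $\tau^*(s)=\max_{[0,s]}\tau$.

(c) On the half-line and on these discs, $h\neq0$, $\big|\log|h|\big|<\epsilon|\tau|$, and $h$ is within $\epsilon$ of $\mathrm{st}\,h$ on the Riemann sphere.

Here $c$ and the meaning of "large" may depend on $\nu$ and $\eta$.

**Lemma 3.6.** *Let $K$ have finite rank and let $y\in\mathbb R^*$. Let $S'\subset K(y)^\times$ be finite, let $\tau'$ be dominant for $K(y)$ with a power in $S'$, and let $\epsilon'>0$. If $K=\mathbb R$, there is an $(S',\tau',\epsilon')$-ray. Otherwise there are a finite set $S\subset K^\times$, which may be enlarged at will, an element $\tau$ dominant for $K$, and $\epsilon>0$, with the following property. Every $(S,\tau,\epsilon)$-ray can be supplemented by an $(S',\tau',\epsilon')$-ray so that all relations on $S\cup S'$ are respected.*

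*Proof.* **Case 1.** *$y$ is algebraic over $K$.* Put in $S$ the non-zero coefficients and the discriminant of the minimal polynomial of $y$. Include also the coefficients expressing the elements of $S'$ as polynomials in $y$. The half-line and the discs form a simply connected set on which the discriminant does not vanish. So the root $y^\nu$ continues over this set, and it is real on the half-line. All relations are respected.

For $h\in S'$ we can write $h^k=cu$, with $k\ge1$, $c\in K$ and $\mathrm{st}\,u=1$. The element $u$ is a root of a polynomial over $K$ whose coefficients are finite and not all infinitesimal. Add $c$ and these coefficients to $S$. Along the ray, the polynomial stays close to a fixed non-zero real polynomial. Hence $u(s)$ cannot cross a small circle about $1$. This gives (a)–(c), where $\tau\asymp\tau'$ is a root of an element of $K$.

**Case 2.** *$y$ is transcendental over $K$.* By Case 1 we may assume that $K$ is real closed. Write the elements of $S'$ as quotients of polynomials in $y$. Once $S$ contains their coefficients, any choice of $y(s)$ respects the relations.

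Among the real parts of the roots of these polynomials, let $y_0$ be nearest to $y$. If $y-y_0$ is comparable with an element of $K$, alter $y_0$ within $K$ so that $y-y_0$ becomes infinitely smaller. Replace $y$ by $|y-y_0|$. Each polynomial now has one term infinitely larger than the others. Indeed, if $y_0$ was not altered, no two terms are comparable. If it was, $y$ is infinitely smaller than every root, and the constant term is the largest.

Thus each $h\in S'$ equals $c_hy^{k_h}(1+o(1))$ with $c_h\in K$, and $h$ is infinite or infinitesimal when $k_h\ne0$. After inverting $y$ if necessary, $\tau'\asymp cy^k$ with $c\in K$ and $k\ge0$ rational. If $K=\mathbb R$, then $y$ is infinite, and we take $y(s)=y^\nu e^s$.

Suppose $K\neq\mathbb R$. For suitable $S$, the same terms remain largest along the ray, and the first and last requirements of (c) hold, as long as
$$|c_-|<\delta|y|,\qquad|y|<\delta|c_+|.\tag{3.2}$$
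Here $\delta>0$ is a small real number and $c_-\ll y\ll c_+$ are positive elements of $K$. An inequality is omitted only if $K$ contains no such element.

If $c_+$ exists, put $m=\delta c_+/4$. Otherwise $y$ exceeds all of $K$, and we let $m$ be a high power of a top element of $K$. In both cases $\tau=|c|m^k$ is dominant for $K$. Enlarge $S$ to contain $m$, $\tau$ and $c_-/m$, take $\epsilon$ small compared with $\delta$, and set
$$y(s)=m(s)\exp\big(e^{-\Lambda s}\log(y^\nu/m^\nu)\big).$$
For each $\nu$, choose $s_1>0$ so that the functions of $S$ vary by a factor less than $2$ on $[0,s_1]$. Then choose $\Lambda$ so that $\frac12\le y(s)/m(s)\le2$ for $s\ge s_1$.

For $s\ge s_1$ and on the discs, (3.2) holds and $|\tau'|$ is comparable with $|\tau|$. So (a)–(c) follow there from the same conditions for $S$.

On $[0,s_1]$, the value $y(s)$ lies between $y^\nu$ and $m^\nu$, up to a factor $2$, so (3.2) again holds. If $c_+$ exists or $k=0$, then $\tau'(s)$ is at least a fixed multiple of $\tau'(0)$. The logarithmic bound then follows from the dominance of $\tau'$. In the remaining case $y(s)$ is infinitely large, $\tau'(s)\ge y(s)^{k/2}$, and $\log|h(s)|=O(\log y(s))$. The bound holds here too. $\square$

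Let $\mathcal R$ be a ring of germs of functions along a filter $\mathcal E$ on $\mathbb C^N$. We assume that the functions are real at real points and that the coordinates are quotients of elements of $\mathcal R$. Let $a\in(\mathbb R^*)^N$ be such that each $E\in\mathcal E$ contains $a^\nu$ for almost all $\nu$. Write $K(a)$ for the field generated by the values $f(a)$, $f\in\mathcal R$.

We call $a$ *$\tau$-tame* if the following holds for every $E\in\mathcal E$, every finite $\mathcal F\subset\mathcal R$, every sufficiently large finite $S\subset K(a)^\times$, and every $\epsilon>0$. There is an $(S,\tau,\epsilon)$-ray whose coordinates trace a curve $\gamma$ in $E$, on the half-line and the discs, such that $f\circ\gamma$ is the function assigned to $f(a)$ for each $f\in\mathcal F$. The function assigned to $0$ is $0$. We call $\gamma$ a *$\tau$-ray*.

The relations among the elements of $S$ are finitely generated, and generators can be included in $\mathcal F$. So, in constructing $\gamma$, they need not be checked separately from the requirement that $f\circ\gamma=0$ whenever $f\in\mathcal F$ and $f(a)=0$.

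Let $\mathcal A$ be the ring of germs, along the filter of domains, of scalar admissible functions of $p$ large and $q$ small variables. A *corner point* is a point $a=(T,z)$ with each $T_i$ positive infinite and each $z_j$ infinitesimal.

**Proposition 3.7.** *Let $a$ be a corner point. Let $O$ be a convex subring of $\mathbb R^*$ containing all $e^{T_i}$, with maximal ideal $\mathfrak m$. There is a corner point $\tilde a\equiv a$ modulo $\mathfrak m$ such that $K(\tilde a)$ has finite rank and lies in $O$, and $\tilde a$ is $\tau$-tame for every $\tau\in K(\tilde a)$ dominant for $O$.*

We prove this by induction on $p$, for all $q$ and $O$. Taking $O=\mathbb R^*$ shows that $K(a)$ itself has finite rank. This has a consequence which is needed during the induction.

**Lemma 3.8.** *Assume Proposition 3.7 for at most $p$ large variables. If $f_1,f_2,\dots$ are uniformly admissible functions of at most $p$ large variables, then in any box their common zero set is that of finitely many of them.*

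*Proof.* Otherwise there are points $a^\nu$ of the box at which $f_1,\dots,f_\nu$ vanish but some $f_j$ does not. After recentring the bounded coordinates, they define a corner point $a$. Let $H$ be a top element of $K(a)$, or $H=2$ if $K(a)=\mathbb R$, and represent it with $H^\nu\ge2$.

If $c_j>0$ decreases fast enough, then $f=\sum c_jf_j^2$ is admissible and $0<f(a^\nu)<(H^\nu)^{-\nu}$ for every $\nu$. Indeed, only the indices $\nu<j$ constrain $c_j$. Then $1/f(a)\in K(a)$ exceeds every power of $H$, a contradiction. $\square$

**3.3. Expansions at the largest scale.** Let $p\ge1$, and assume Proposition 3.7 for smaller $p$. Number the coordinates of $a$ so that $T_1$ is largest and $T_1,\dots,T_r$ are those comparable with it. The *weight* of a rational linear form $\lambda$ in $T_1,\dots,T_r$ is $w(\lambda)=\mathrm{st}(\lambda/T_1)$.

Choose $t_1=T_1,t_2,\dots,t_k$ among these variables so that their weights form a rational basis of the image of $w$. Choose a basis $\sigma_j$ of $\ker w$ with $\sigma_j(a)\ge0$. Scale it so that each $T_i$, $i\le r$, is a rational combination of the $t_j$ plus an integral combination of the $\sigma_j$.

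We introduce new coordinates $b$, and write $(T,z)=\iota(b)$. The large ones are $T_{r+1},\dots,T_p$ and the infinite $\sigma_j$. The small ones are $z$, the $1/t_j$, and $\sigma_j-\mathrm{st}\,\sigma_j$ for the finite $\sigma_j$. There are fewer than $p$ large coordinates. Let $\mathcal A'$ be the ring of admissible germs in $b$.

Apply the inductive hypothesis to $\iota^{-1}(a)$ and to
$$O'=\{h:\log(2+|h|)\ll T_1\}.$$
We obtain a $t_1$-tame point $\tilde b$ whose field $K=K(\tilde b)\subset O'$ has finite rank. Put $x=e^{-t_1}$. The maximal ideal of $O'$ consists of the elements bounded by a positive power of $x$. Hence, for some rational $\kappa>0$ and some infinitesimal vector $v$,
$$a=\iota(\tilde b)+x^\kappa v.\tag{3.3}$$

Let $\mathcal E$ be the filter on complex $b$-space generated by the following sets:

- the domains, and the set $\mathrm{Re}\,t_1>\frac12|t_1|$;
- the sets $f=0$, where $f\in\mathcal A'$ and $f(\tilde b)=0$;
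- the sets on which a quotient $h$ of elements of $\mathcal A'$, both non-zero at $\tilde b$, satisfies condition 3.5(c) with $\tau=t_1$.

Every member of $\mathcal E$ contains $t_1$-rays. Only the condition on $\mathrm{Re}\,t_1$ needs comment. On the disc of radius $t_1^*(s)^{-\eta/2}$, the function $\log|t_1|$ is positive and harmonic. By Harnack's inequality, $\log t_1$ varies by $O(t_1^*(s)^{-\eta/2}\log t_1(s))$ on the disc of radius $t_1^*(s)^{-\eta}$. So on that disc,
$$t_1=t_1(s)(1+o(1)).\tag{3.4}$$

We now construct rings of functions of $b$ and of $n$ further variables $v$. A *term* of weight $w(\lambda)$ is an expression $Qe^{-\lambda}$, where $\lambda$ is a rational form in $t_1,\dots,t_k$. Here $Q$ is a polynomial in $v$ with coefficients $f/d$, where $f,d\in\mathcal A'$ and $d(\tilde b)\ne0$. Note that $\lambda$ is determined by its weight. For every $\eta>0$, on a suitable $E\in\mathcal E$,
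$$|(f/d)e^{-\lambda}|\le|x|^{w(\lambda)-\eta}.\tag{3.5}$$

A *series* is a formal sum $\sum F_\lambda$ of terms, with finitely many below each weight. Its denominators must be powers of a single $d$, and its numerators must be uniformly admissible. Write $F_{<N}$ for the sum of the terms of weight less than $N$.

We consider pairs, denoted simply by $F$, consisting of a series and a function $F(b,v)$. The function is a power series in $v$. Its coefficients are defined on some $E\in\mathcal E$, real at real points, and holomorphic along holomorphic discs in $E$.

Choose positive numbers $C,c,\varrho_1,\dots,\varrho_n$. For fixed $b$, let $|\cdot|$ be the sum of the absolute values of the monomials of a power series at $|v_i|=|x|^{-\varrho_i}$. Put $\Gamma(N)=((N+2)^C|x|^c)^N$ for real $N\ge0$. If $F$ has no terms of negative weight, set
$$\|F\|_b=\sum_\lambda\frac{|F_\lambda|}{\Gamma(w(\lambda))}+\sup_{N\ge0}\frac{|F-F_{<N}|}{\Gamma(N)},\qquad\|F\|=\sup_{b\in E}\|F\|_b.$$
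These norms decrease when $E$ shrinks, when $C$ increases, and when $c$ or the $\varrho_i$ decrease. They are submultiplicative, because $\Gamma(N)\Gamma(N')\le\Gamma(N+N')$ and
$$FF'-(FF')_{<N}=\sum_{w(\lambda)<N}F_\lambda\,(F'-F'_{<N-w(\lambda)})+(F-F_{<N})F'.$$

Let $\mathcal G_n$ consist of the sums of two pairs: a finite series paired with its own sum, and a pair whose norm is finite for some choice of the parameters.

**Lemma 3.9.** (a) *$\mathcal G_n$ is a ring, and it is preserved by real linear changes of $v$.*

(b) *If all terms of $F\in\mathcal G_n$ have positive weight, the parameters can be chosen to make $\|F\|$ arbitrarily small.*

(c) *For $f\in\mathcal A$, the function $f(\iota(b)+x^\kappa v)$ underlies an element of $\mathcal G_{p+q}$.*

*Proof.* For all large $N_1$, the tail $F-F_{<N_1}$ has finite norm, with parameters independent of $N_1$. Up to a constant, only $N\ge N_1$ contributes to that norm.

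(a) A term of weight $w$ is bounded by some $|x|^{-L}$. For large $N$, the product $|x|^{-L}\Gamma(N)$ is at most $\Gamma(N+w)$ computed with the parameters $(2C,c/2)$. So a term times a tail has finite norm, and $\mathcal G_n$ is a ring. A linear change of $v$ is absorbed by decreasing the $\varrho_i$.

(b) Halving $c$ multiplies the norm of the tail by $O(|x|^{cN_1/2})$. The finitely many other terms are controlled by (3.5), once $c$ and the $\varrho_i$ are small. Now shrink $E$.

(c) Apply Lemma 3.2 to $f((T,z)+u)$ and put $u=x^\kappa v$. Each $f_\mu\mathbf X^\mu$ which occurs is a term, whose weight lies between $c_1|\mu|$ and $c_2|\mu|$ for positive constants $c_1,c_2$. For $d$ we take the product of the $1/t_j$ and the $e^{-\sigma_j}$. On a suitable $E$, the size of $\mathbf X$ is at most a positive power of $|x|$.

The difference $F-F_{<N}$ is the remainder in (3.1) at order $\lceil N/c_2\rceil$, minus some terms with $N/c_2\le|\mu|<N/c_1$. So (3.1) gives a finite norm when $C$ is large and $c$ is small. $\square$

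Call $F\in\mathcal G_n$ *flat* if all coefficients of its series vanish at $\tilde b$.

**Lemma 3.10.** *If $F$ is flat, there is $E\in\mathcal E$ such that $F(\gamma(s),\cdot)=0$ along every $t_1$-ray $\gamma$ in $E$.*

*Proof.* By Lemma 3.8 we can choose $E$ so that all the numerators vanish at its real points. They then vanish along $\gamma$, on the discs as well as on the half-line. So there $|F|\le C'\Gamma(N)$ for all large $N$. Taking $(N+2)^C|x|^c=1/e$ gives
$$|F|\le\exp(-|x|^{-c'})$$
for some $c'>0$, once $|x|$ is small.

Fix $v$ with $|v_i|\le1$, and fix a large $s_0$. There are arbitrarily large $s$ with $t_1(s)=t_1^*(s)$. For such an $s$, write $t$ for this value and put $r=t^{-1/2}$. The function $F(\gamma(\cdot),v)$ is holomorphic and bounded by $1$ on every disc of radius $r$ centred in $[s_0,s]$. By (3.4), it is at most $\exp(-e^{c't/2})$ on the last of these discs.

Apply the three circles theorem along a chain of $O(s/r)$ discs. This gives
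$$|F(\gamma(s_0),v)|\le\exp\big(-e^{c't/2-C''s\,t^{1/2}}\big).$$
By 3.5(a), $s=O(\log t)$, so the right side tends to zero. Thus $F(\gamma(s_0),v)=0$ for all large $s_0$, and analytic continuation completes the proof. $\square$

Enlarge $\mathcal E$ by the sets $\{b:F(b,\cdot)=0\}$, for flat $F$. Every member still contains $t_1$-rays, and hence contains $\tilde b^\nu$ for almost all $\nu$. Let $W_n$ be the quotient of $\mathcal G_n$ by the flat elements. Its elements are now well-defined germs of functions along the sets $E\times\{|v|<\epsilon\}$.

**Lemma 3.11.** *$W_0$ is a field. Given finitely many non-zero elements of $W_n$, $n\ge1$, there is a real linear change of $v$ after which each has the form $UQ$. Here $U=1+O(|x|^c)$ is a unit, and $Q\in W_{n-1}[v_n]$ has leading coefficient in $W_0^\times$. Every element of $W_n$ is congruent modulo $Q$ to an element of $W_{n-1}[v_n]$.*

*Proof.* Represent a non-zero element by $F$, and remove finitely many flat terms. After a generic linear change, its first term is a polynomial of some total degree $l$ in which the coefficient of $v_n^l$ is non-zero at $\tilde b$. Divide by this coefficient and by the exponential. Then $F=F_0+F_+$, where $F_0$ has weight zero and is monic in $v_n$, and $F_+$ has positive weights. If $n=0$ or $l=0$, a Neumann series inverts $F$, by Lemma 3.9(b).

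Otherwise take $\varrho_n=2\varrho$ and $\varrho_i=\varrho$ for $i<n$, with $\varrho$ small. By (3.5) and Lemma 3.9(b), we can arrange that
$$\|F-v_n^l\|_b\le\tfrac12|x|^{-2l\varrho}.$$
Let $\mathsf q$ denote the quotient on division by $v_n^l$. It has norm at most $|x|^{2l\varrho}$. So the operator $Y\mapsto\mathsf q((v_n^l-F)Y)$ has norm at most $\frac12$.

Its Neumann series also converges formally, with finitely many contributions in each weight. Indeed, the part of weight zero lowers the degree in which $v_n$ counts twice, and the rest raises weights by a definite amount.

Any $F'\in\mathcal G_n$ has positive weights after multiplication by a power of $x$. The Neumann series therefore gives $F'=YF+Z$, with $Y,Z\in\mathcal G_n$ and $Z$ of degree less than $l$ in $v_n$. For $F'=F_+$, both $Y$ and $Z$ have positive weights, and $(1-Y)F=F_0+Z$. $\square$

**3.4. Proof of o-minimality.** When $p=0$ there is no variable $b$, and we let $W_n$ be the ring of convergent real power series in $v$. Lemma 3.11 is then the classical Weierstrass theorem, with $U=1+O(|v|)$.

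In either case, for infinitesimal $v\in(\mathbb R^*)^n$, let $K_n(v)$ be the field generated by the values of $W_n$ at $(\tilde b,v)$. These values lie in $O$. By Cauchy's estimates, their classes modulo $\mathfrak m$ depend only on $v$ modulo $\mathfrak m$.

**Lemma 3.12.** *For every infinitesimal $v$:*

(a) *$K_0$ has finite rank, and $\mathrm{rank}\,K_n(v)\le\mathrm{rank}\,K_0+n$;*

(b) *$(\tilde b,v)$ is $\tau$-tame for $W_n$ whenever $\tau$ is dominant for $K_n(v)$ and has a power in that field;*

(c) *there is $\tilde v\equiv v$ modulo $\mathfrak m$ with $K_n(\tilde v)\subset O$.*

*Proof.* Let $n=0$. There is nothing to prove if $p=0$. Otherwise each non-zero element of $W_0$ has the form $he^{-\lambda}(1+O(|x|^c))$, with $h(\tilde b)\in K^\times$. This gives (a) and (c).

It also shows that, on a suitable $E$, such an element stays close to its standard part and the logarithm of its modulus is $O(|t_1|)$. A dominant $\tau$ satisfies $\tau\gg t_1$, so $|\tau/t_1|$ is as large as we please on a suitable $E$. The $t_1$-rays in $E$ are then $\tau$-rays, which proves (b).

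Now let $n\ge1$, write $v=(v',v_n)$, and argue by induction.

(a) By Lemma 3.11, after a linear change, any finitely many elements of $K_n(v)^\times$ are comparable with elements of $K_{n-1}(v')(v_n)$.

(b) Include in $\mathcal F$ numerators and denominators for the elements of $S$. Prepare the non-zero elements of $\mathcal F$ simultaneously, as $f=U_fQ_f$. On a suitable member of the filter, all $U_f$ are as close to $1$ as we please. So it suffices to find a ray for $v_n$, the values of the $Q_f$, and the corresponding quotients. These lie in $K_{n-1}(v')(v_n)$.

Lemma 3.6 reduces this to finding a ray for $(\tilde b,v')$, which exists by induction. If $K_{n-1}(v')=\mathbb R$, we keep $v'=0$ fixed. Polynomial relations are respected, so each $Q_f$ which vanishes at the point vanishes along the ray.

(c) If no non-zero element of $W_n$ has its value in $\mathfrak m$, take $\tilde v=v$. Otherwise, after a linear change, some monic $Q\in W_{n-1}[v_n]$ has its value in $\mathfrak m$. Choose $\tilde v'\equiv v'$ with $K'=K_{n-1}(\tilde v')\subset O$. The real closure of $K'$ also lies in $O$, and being a field it meets $\mathfrak m$ only in $0$.

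Since $Q(\tilde v',v_n)\in\mathfrak m$, some root $\tilde v_n$ of $Q(\tilde v',\cdot)$ is congruent to $v_n$ modulo $\mathfrak m+i\mathfrak m$. Its imaginary part is algebraic over $K'$ and lies in $\mathfrak m$, so it is zero. Division by $Q$ gives $K_n(\tilde v)=K'[\tilde v_n]\subset O$. $\square$

*Proof of Proposition 3.7.* For $p=0$ this is Lemma 3.12. For $p\ge1$, apply Lemma 3.12(c) to the vector $v$ in (3.3), and put $\tilde a=\iota(\tilde b)+x^\kappa\tilde v$. By Lemma 3.9(c), $K(\tilde a)\subset K_{p+q}(\tilde v)\subset O$. An element dominant for $O$ is dominant for $K_{p+q}(\tilde v)$. The map $(b,v)\mapsto\iota(b)+x^\kappa v$ sends a suitable member of the filter into any given domain. It therefore sends the rays of Lemma 3.12(b) to the rays required. $\square$

*Proof of Theorem 3.4.* Parametrise a box by Euclidean space, using the maps $t\mapsto R+t^2$ and $t\mapsto2rt/(1+t^2)$. Compose admissible functions with these parametrisations and with affine maps. Let $\mathfrak F_n$ consist of the quotients, with nowhere vanishing denominator, of polynomials in such functions and in the coordinates. This family has the closure properties of Theorem 2.3.

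Suppose that a square system has distinct non-degenerate solutions $y^\nu$. Form a corner point $a$ as follows. For each $y_i$, use the coordinate $y_i-\mathrm{st}\,y_i$ if $y_i$ is finite, and $1/y_i$ otherwise. For each argument of each admissible function in the system, use the argument itself if it is infinite, and its difference from its standard part otherwise. The system, and the relations expressing the arguments in terms of $y$, become the vanishing of finitely many elements of $\mathcal A$. The Jacobian determinant is a quotient of elements of $\mathcal A$.

The field $K(a)\ne\mathbb R$ has a top element $H$. Let $O$ be the convex hull of $K(a)$, and take $\tilde a$ from Proposition 3.7. For $f\in\mathcal A$ we have $f(a)\equiv f(\tilde a)$ modulo $\mathfrak m$, and both values lie in subfields of $O$. So they vanish together. Hence $\tilde a$ also represents non-degenerate solutions, and $H(\tilde a)$ is dominant for $O$.

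A ray now gives a curve of solutions which starts at a non-degenerate solution and along which $H\to\infty$. But a curve of solutions starting at a non-degenerate solution is constant. This contradiction verifies the remaining hypothesis of Theorem 2.3. $\square$

From now on, *definable* refers to this structure.

## 4. Local models for the ends

We assume that $(X,g)$ is real-analytic. Fix a finite oriented analytic atlas and an analytic embedding of $X$ in a Euclidean space. A *polynomial on $X$* is the restriction of a polynomial on that space.

**4.1. The equation on a neck.** In a coordinate patch, put $L_x=g(x)^{-1/2}$. A neck with centre $x$ and outer radius $\varrho$ is parametrised by
$$(t,\theta)\longmapsto x+\varrho e^{-t}L_x\theta,\qquad0\le t\le T,\quad\theta\in S^3.$$
The pulled-back conformal structure depends holomorphically on $(\varrho e^{-t},x)$, and it is cylindrical when $\varrho e^{-t}=0$. For a suitable orientation of $S^3$, the connection $\alpha(t)+\beta(t)\,dt$ is therefore anti-self-dual exactly when
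$$\alpha'=d_\alpha\beta-B(\varrho e^{-t},x)*F_\alpha.$$
Here $B$ is a holomorphic family of smooth endomorphisms of $T^*S^3$, with $B(0,x)=1$.

As in [M-M-R], we use the gauge $d^*\alpha=0$, $\int_{S^3}\beta=0$. For small $\alpha$, applying $d^*$ to the equation determines $\beta$. Let $D=*d$ on coclosed one-forms. Its eigenvalues are $\pm2,\pm3,\dots$. Let $\Pi_\pm$ be the orthogonal projections from all one-forms onto its positive and negative subspaces. The equation becomes
$$\alpha'+D\alpha=\mathcal L(\varrho e^{-t},x,\alpha)\,\alpha,\tag{4.1}$$
where
$$\mathcal L\eta=D\eta-\big(1-d_\alpha(d^*d_\alpha)^{-1}d^*\big)B*\big(d\eta+\tfrac12[\alpha\wedge\eta]\big).$$

Fix $m=6$. The operator $\mathcal L:H^{m+1}\to H^m$ depends holomorphically on $\varrho e^{-t}$, $x$ and $\alpha\in H^m$. Its norm is at most $C(|\varrho e^{-t}|+\|\alpha\|_{H^m})$. For a weight function $\omega$, put
$$\|\alpha\|_\omega=\|\omega\alpha\|_{L^2H^{m+1}}+\|\omega\alpha\|_{L^\infty H^{m+1/2}}.$$
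We prescribe the *incoming data* $\phi=(\phi_+,\phi_-)=(\Pi_+\alpha(0),\Pi_-\alpha(T))$ in $H^{m+1/2}$. Let $\chi$ be a translate of a fixed smooth function which rises from $0$ to $1$ on the unit interval following the midpoint of the neck.

**Proposition 4.1.** *Let $\varepsilon$ be small, $T>4$, $|\varrho|<\varepsilon$ and $\|\phi\|<\varepsilon$. Then the following hold, with constants independent of $\varepsilon$ and $T$.*

(a) *Equation (4.1) has a solution with incoming data $\phi$ and $\|\alpha\|_\omega\le C\varepsilon$, where $\omega=e^{\min(t,T-t)}$. It coincides with any smooth solution having the same data and satisfying $\sup_t\|\alpha\|_{H^{m+1}}\le\varepsilon$.*

(b) *The map $\mathcal N(T,\varrho,x,\phi)=(\Pi_-\alpha(0),\Pi_+\alpha(T))$ is admissible, and $\|D_\phi\mathcal N\|\le C(\varepsilon+e^{-T})$. For every polynomial $\psi$ on $X$, the integral of $\psi|F|^2$ over the neck is admissible.*

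(c) *Identify necks of nearby lengths $T'$ with $[0,T]$ by $t=s+(T'-T)\chi(s)$, and use the norm with weight $1$. The derivatives of $\alpha$ in $\phi,\varrho,x$ are bounded. Its derivative in $T$ is $O(e^{-T/2})$. Its derivative in $\phi_-$ is $O(e^{-T/2})$ on $[0,T/2]$.*

*Proof.* **Step 1.** *Complex lengths.* Let $T\in\Omega(4,\frac12)$ and $L=\mathrm{Re}\,T$. We solve along the path $t(s)=s+i(\mathrm{Im}\,T)\chi(s)$, $0\le s\le L$. Put $\alpha_0=e^{-tD}\phi_++e^{-(t-T)D}\phi_-$ and
$$(\mathsf Gf)(s)=\int_0^se^{-(t(s)-t(\sigma))D}\Pi_+f\,d\sigma-\int_s^Le^{-(t(s)-t(\sigma))D}\Pi_-f\,d\sigma.$$
The eigenvalues of $D$ have modulus at least $2$. Young's inequality on each eigenspace therefore gives
$$\|\mathsf Gf\|_\omega\le C\|\omega f\|_{L^2H^m}\quad\text{whenever }|(\log\omega)'|\le1.\tag{4.2}$$
For $|\zeta|<2$, consider the equation
$$\alpha=\alpha_0+\zeta\,\mathsf G\big(t'\,\mathcal L(\varrho e^{-t},x,\alpha)\alpha\big).\tag{4.3}$$
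Take $\omega=e^{\min(s,L-s)}$. Then $|t'|\le C\omega$, since $|\mathrm{Im}\,T|<e^{L/2}$. On a ball $\|\alpha\|_\omega\le C\varepsilon$, we have $\|\mathcal L\|\le C\varepsilon/\omega$. The right side of (4.3) is thus a contraction of this ball, with constant $O(\varepsilon)$.

This gives the solution and the bound on $D_\phi\mathcal N$. For real $T$, the estimate (4.2) with $\omega=1$, applied to the difference of two solutions, gives the uniqueness in (a).

**Step 2.** *Admissibility.* Replace $\mathcal L$ by a Taylor polynomial in $(\varrho e^{-t},\alpha)$, and project the equation onto finitely many eigenspaces of $D$. The resulting maps are uniform contractions and converge pointwise to the original map. So their fixed points converge to the solution of (4.3).

For the truncated equation, the coefficient of $\zeta^n$ in $\alpha$ is a finite sum of expressions
$$e^{jt+kT}Q(t,T),\qquad j,k\in\mathbb Z,\quad\deg Q\le n.$$
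This follows by induction on $n$: the eigenvalues are integers, and each integration raises the degree by at most one. At $t=0$ and $t=T$, these coefficients are entire in $T$ and have the property required in Definition 3.1. The truncated boundary values are therefore uniformly bounded presentations, and so is their limit.

The integral of $\psi|F|^2$ has the form $\int Q(\varrho e^{-t},x,\alpha)\,dt$, where $Q$ is holomorphic and $O(\|\alpha\|_{H^m}^2)$. It is bounded, because $|t'|\le C\omega$. The same truncation shows that $\zeta$ times this integral is a presentation.

**Step 3.** *Derivatives.* Differentiate (4.1) for real $T$ and apply (4.2). The linearisation of the right side is $O(\varepsilon)$ for every weight allowed there. Differentiation in $T$ produces a source which is supported in $s\ge T/2$ and has norm $O(e^{-T/2})$. For the derivative in $\phi_-$, use the weight $e^{T-s}$. $\square$

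The estimates in (c) also control the derivatives of the whole connection form in $L^4$, a norm which is conformally invariant on one-forms.

**4.2. Bubble tree configurations.** Let $\mathcal I$ be a finite rooted tree with root $0$, and write $I_-$ for the parent of a vertex $I$. We reserve the letter $i$ for the children of the root. To each $I\ne0$ we attach a fixed radius $r_I<\varepsilon$, a large length $T_I$, and a centre $q_I$ near a reference centre.

Put $x_i=q_i$ and $\varrho_i=r_i$. For the other vertices put $x_I=\varphi_{I_-}(q_I)$ and $\varrho_I=\lambda_{I_-}r_I$, where
$$\lambda_I=\varrho_Ie^{-T_I},\qquad\varphi_I(y)=x_I+\lambda_IL_{x_I}y.$$
The necks with parameters $(x_I,\varrho_I,T_I)$ divide $X$ into pieces. The root piece is $X$ with small holes removed. Each other piece is the image under $\varphi_I$ of the unit ball with small holes removed.

We identify each piece with a fixed manifold $Y_I$. To do so, take the affine map from each reference hole to the actual hole, and cut off its difference from the identity within a distance $O(r_J)$ of that hole. The pulled-back conformal structures on the $Y_I$ are holomorphic in $(q,e^{-T})$, because $g$ is analytic. On $Y_0$ they depend only on the $q_i$.

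A *type* consists of the tree, the coordinate patches, the radii, the reference centres, and bundles over the $Y_I$ trivialised along their boundaries. We take rational radii and reference centres, so there are countably many types.

A *configuration* consists of $(T,q)$ and anti-self-dual connections $A_I$ of class $H^{m+1}$ on the $Y_I$, subject to a matching condition for each neck. Let $b_I$ be the pair of tangential boundary values at the two ends of the neck, and put $\phi_I=(\Pi_+,\Pi_-)b_I$. The condition is that $\|\phi_I\|<\varepsilon$ and
$$b_I=\phi_I+\mathcal N(T_I,\varrho_I,x_I,\phi_I).\tag{4.4}$$

Inserting the neck solutions gives a piecewise $C^2$ connection on $X$, whose tangential components are continuous across the boundary spheres. In temporal gauges on collars of these spheres it is Lipschitz and anti-self-dual. So it is gauge equivalent to a smooth connection. Its bundle depends only on the type.

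**Lemma 4.2.** *Every sequence in $M^\le$ has a subsequence represented by configurations of one type, for which $T_I\to\infty$, $q_I\to q_I^\infty$, and $A_I\to A_I^\infty$ smoothly. Moreover:*

(a) *for $I\ne0$, either $A_I^\infty$ is not flat or $Y_I$ has at least two holes, and $A_I^\infty$ has energy greater than $\varepsilon_0$ if $Y_I$ has no holes;*

(b) *the Uhlenbeck limit restricts to $A_0^\infty$, and its atoms lie at the points $q_i^\infty$.*

*Proof.* We use bubble tree convergence [T88, §5], [F95, §§4.2–4.3]. Its proof needs only Uhlenbeck's theorems and the energy gap on $S^4$, and it applies to any compact $G$. It provides a tree, centres and scales for which the rescaled connections converge smoothly, modulo gauge, away from the attaching points. Every flat bubble has at least two children. The energy on the necks is as small as we please once the pieces are taken large enough. Taking them large gives (a) and (b).

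By the small energy regularity estimate, the curvature and its derivatives are uniformly small on the necks, in the cylindrical metric. Each slice $S^3$ then has a gauge in which $\alpha$ is small and coclosed. This gauge is unique up to a constant element of $G$, and it can be chosen smoothly in $t$. An ordinary differential equation for that constant removes the mean of $\beta$.

The transition functions to the convergent gauges on the pieces converge on the boundary spheres, along a subsequence. We absorb their limits into the boundary trivialisations. The remaining factors tend to the identity, and we extend them over the pieces. Equation (4.4) now follows from Proposition 4.1(a). $\square$

We call $(q^\infty,A^\infty)$ a *limit configuration*, lying *over* the Uhlenbeck limit.

**4.3. Charts.** Fix a limit configuration, and write $A_I=A_I^\infty+a_I$ and $u=(a_I)$. On each $Y_I$ choose a metric in the limiting conformal class which is within $O(\varepsilon)$ of the cylindrical metric on unit collars of the boundary.

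For $I\ne0$, let $\mathrm{Aut}_I$ be the group of gauge transformations equal to the identity on $\partial Y_I$. Let $\mathrm{Aut}_0$ consist of those which are constant on each boundary sphere of $Y_0$. We require $a_I$ to be $L^2$ orthogonal to the $\mathrm{Aut}_I$ orbit of $A_I^\infty$. This means that $d^*_{A_I^\infty}a_I=0$, together with finitely many linear conditions when $I=0$.

The usual proof of the slice theorem applies, with the Dirichlet Laplacian. It shows that every nearby configuration can be put in this gauge by transformations near the identity. We treat the root first, conjugate the adjacent necks by the resulting constants, and extend these constants over the next pieces by a cutoff. The slice theorem also gives the following fact.

(4.5) *If $a_0$ is small and lies in the slice, and $A_0^\infty+a_0$ is $\mathrm{Aut}_0$-equivalent to $A_0^\infty$, then $a_0=0$.*

**Proposition 4.3.** *If $\varepsilon$ is small, then for every limit configuration there are an admissible map $u(T,q,y)$, with $y$ in a finite-dimensional space, and a scalar admissible function $f(T,q,y)$ with the following properties. The zeros of $f$ in a small box about $(\infty,q^\infty,0)$ are configurations. Up to gauge equivalence, they include all configurations close enough to the limit. Moreover, $\partial u/\partial T_I=O(e^{-T_I/2})$.*

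*Proof.* Collect the anti-self-duality equations, the slice conditions and (4.4) into one equation $\Psi(T,q,u)=0$, with values in a Hilbert space. By Proposition 4.1(b), $\Psi$ is admissible. By continuity, $\Psi(\infty,q^\infty,0)=0$. We claim that $D_u\Psi$ at this point has finite-dimensional kernel and closed range.

Let $a$ be a one-form on a piece, $b$ its tangential boundary value, and $\phi$ the incoming part of $b$. With $A=A_I^\infty$, put
$$e(a)=\|d_A^+a\|_{H^m}+\|d_A^*a\|_{H^m}+\|a\|_{H^m}.$$
Then
$$\|b\|_{H^{m+1/2}}\le C_0\|b-\phi\|_{H^{m+1/2}}+Ce(a),\qquad\|a\|_{H^{m+1}}\le C\big(\|b\|_{H^{m+1/2}}+e(a)\big),\tag{4.6}$$
where $C_0$ is an absolute constant.

To see this, cut $a$ off in a collar and separate variables for the cylindrical metric. On coclosed tangential forms the operator is $\partial_t+D$, and $b-\phi$ contains the modes which decay into the piece. On forms $d\psi+\beta\,dt$ the system is $\psi'=\beta$, $\beta'=\Delta\psi$, and $b-\phi$ supplies the Dirichlet data for $\psi$. The $O(\varepsilon)$ change in the leading coefficients is absorbed, and interior estimates handle the rest of the piece.

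Since $\|D_\phi\mathcal N\|\le C\varepsilon$ in the limit, (4.6) proves the claim once $CC_0\varepsilon<\frac12$.

Choose a linear map $\kappa$ of finite rank such that $(\kappa,D_u\Psi)$ has a bounded left inverse $\mathsf P$. By Lemma 3.3, the equation $\mathsf P(\kappa u-y,\Psi)=0$ has a unique small solution $u(T,q,y)$, which is admissible. Every small solution of $\Psi=0$ arises in this way, with $y=\kappa u$.

Let $f=\langle\Psi,\Psi\rangle$, evaluated at $u(T,q,y)$, where the inner product is extended complex bilinearly. The derivative bound follows by differentiating the equation for $u$ and using Proposition 4.1(c). $\square$

The zero set $Z$ of $f$ in a small box, with its map $\pi:Z\to M^\le$, will be called a *chart*. We use the coordinates $(e^{-T/4},q,y)$. In these coordinates $Z$ is bounded and definable, and $u$ is Lipschitz. We always take the box so small that every hole contains energy greater than $\varepsilon_0$.

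**Corollary 4.4.** *Choose an arbitrarily small chart at each limit configuration. Finitely many of these charts cover $M^\le$. For each $\xi\in\overline M$, finitely many of those lying over $\xi$ cover the intersection of $M$ with a neighbourhood of $\xi$.*

*Proof.* The configurations and limit configurations of a given type form a separable metric space, and there are countably many types. So countably many of the neighbourhoods in Proposition 4.3 contain all the limit configurations. Enumerate the corresponding charts. If the $\nu$-th point of a sequence lay outside the first $\nu$ charts for every $\nu$, Lemma 4.2 would be contradicted. The second assertion is proved in the same way, using sequences which converge to $\xi$. $\square$

**4.4. Estimates for the $L^2$ metric.** On a chart put $\mu=\max_ie^{-T_i/4}$, where $i$ runs over the children of the root. If there are none, put $\mu=0$.

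**Proposition 4.5.** *For each sufficiently small chart there is a linear map $\ell$ of finite rank with the following property. Put $h=(\ell(a_0),(q_i))$. Then for every $C^1$ path $\gamma$ in $Z$, the $D_2$-speed of $\pi\circ\gamma$ is at most*
$$C\big(|\dot h|+\mu|\dot\gamma|\big)\le C'|\dot\gamma|.$$

*Proof.* Near a given parameter value, identify the necks as in Proposition 4.1(c). We obtain connections $\mathbf A_\sigma$ on a fixed union of pieces and cylinders, and bi-Lipschitz maps $\Phi_\sigma$ from this union to $X$. Let $V=\dot\Phi\circ\Phi^{-1}$. Lifting the isotopy by parallel transport shows that the speed is at most
$$\|\dot{\mathbf A}\|_{L^2(X,g)}+\|\iota_VF\|_{L^2(X,g)}.$$

Put $\vartheta=\sum_i|\dot q_i|+\mu|\dot\gamma|$, and note that $e^{-T_i/2}|\dot T_i|\le4\mu|\dot\gamma|$. On the root piece and on the outer halves of the adjacent necks, $\Phi$ depends only on the $q_i$. The rest of $X$ lies in balls of radius $O(\mu^2)$. The formulas of §4.2 therefore give $|V|\le C\vartheta$. So the second term is at most $CE_0^{1/2}\vartheta$.

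By Proposition 4.1(c), $\|\dot{\mathbf A}\|_{L^4}\le C|\dot\gamma|$. By Hölder's inequality, the small balls contribute $O(\mu^2|\dot\gamma|)$ to the first term. By Proposition 4.1(c) again, the remaining region contributes at most $C(\|\dot a_0\|_{H^{m+1}}+\vartheta)$.

Finally, differentiate the equations on $Y_0$ and the components of (4.4) on $\partial Y_0$. Then (4.6) and Proposition 4.1(c) give
$$\|\dot a_0\|_{H^{m+1}}\le C(\|\dot a_0\|_{H^m}+\vartheta).$$
The inclusion $H^{m+1}\subset H^m$ is compact. So $\|\dot a_0\|_{H^m}$ may be replaced here by $|\ell(\dot a_0)|$, for a suitable $\ell$ of finite rank. $\square$

## 5. Structure of the compactified moduli space

**5.1. A definable embedding.** Choose connected open sets $C_1,\dots,C_n\subset X$, with $n>4E_0/\varepsilon_0$, which have disjoint closures and are such that each $\pi_1(C_j)\to\pi_1(X)$ is onto. Thin neighbourhoods of disjoint bouquets of circles will do. Choose $\rho_0>0$ and polynomials $\psi_j\ge0$ on $X$ such that $\psi_j\ge1$ within distance $\rho_0$ of $C_j$, and $\sum\psi_j\le2$.

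Let $e_j$ be the integral of $\psi_j$ against the energy measure. Since $\sum e_j\le2E_0$, we have:

(5.1) *For any two points of $\overline M\cup M^\le$, there is a $j$ with $e_j<\varepsilon_0$ at both.*

We take $\varepsilon$ so small that the holes of the root, together with the supports of their cutoffs, have diameter less than $\rho_0$. Call $C_j$ *clear* for a chart if it misses these sets. If $C_j$ is not clear, then $e_j>\varepsilon_0$ throughout the chart. By (5.1), every non-empty chart has a clear $C_j$.

Fix a countable dense family of based piecewise smooth loops in each $C_j$. A *Wilson function* of $C_j$ is a conjugation-invariant polynomial in the holonomies around finitely many of these loops. The Wilson functions are spanned by a countable family.

**Lemma 5.1.** *For each $j$ there is a finite vector $w_j$ of Wilson functions which separates the points of $M^\le$ at which $e_j<\varepsilon_0$.*

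*Proof.* Anti-self-dual connections are analytic in local Coulomb gauges. For an analytic connection, the restricted holonomy group of a connected open set equals that of the whole manifold [K-N, II.10]. Since $\pi_1(C_j)$ maps onto $\pi_1(X)$, the full holonomy groups of $C_j$ and $X$ agree as well.

Suppose that all Wilson functions of $C_j$ agree on $A$ and $A'$. By compactness of $G$, a single conjugation matches all their holonomies in $C_j$. Applying the preceding paragraph to the product connection shows that $A$ and $A'$ are isomorphic over $X$.

Cover $M^\le$ by finitely many charts. On a chart for which $C_j$ is clear, each holonomy is an entire function of $a_0$, bounded on bounded sets. So the Wilson functions are uniformly admissible there. Apply Lemma 3.8 to their differences on the product of each pair of such charts. $\square$

Choose $k\ge2E_0/\varepsilon_0$ at least as large as the degrees of the $\psi_j$. Let $\psi$ run over a basis of the polynomials of degree at most $k$. For $\xi=([A],\mu)\in\overline M$ with energy measure $e_\xi$, define
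$$\Xi(\xi)=\Big(\big(\textstyle\int\psi\,de_\xi\big)_\psi,\ \big(\max(\varepsilon_0-e_j(\xi),0)\,w_j(A)\big)_j\Big).$$

*Proof of Theorem 1.3.* Where $e_j<\varepsilon_0$ there is no atom near $C_j$, so $w_j$ is continuous there. As $w_j$ is bounded, $\Xi$ is continuous.

Suppose that $\Xi(\xi)=\Xi(\xi')$. By (5.1) and Lemma 5.1, the two connections are isomorphic. The two atomic measures then have the same moments up to degree $k$. Together they have at most $k$ atoms, so they coincide. Thus $\Xi$ embeds the compact space $\overline M$.

On every chart, $\Xi\circ\pi$ is continuous and definable. Indeed, a moment is the sum of integrals over the pieces, which are holomorphic in $(q,e^{-T},u)$, and integrals over the necks, which are admissible by Proposition 4.1(b). The function $w_j$ is admissible if $C_j$ is clear, and otherwise the $j$-th component of $\Xi$ is zero.

By Corollary 4.4, $\Xi(M)$ is a finite union of definable sets. Its closure is $\Xi(\overline M)$.

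The stabiliser of a connection is the centraliser of its holonomies around the chosen loops in a clear $C_j$. Treat a matrix in $G$ as an additional variable. By Lemma 3.8, finitely many loops then suffice on each chart. Hence $\Xi(M^*)$ is definable. The triangulation theorem completes the proof. $\square$

We now identify $\overline M$ with its image. The remaining arguments apply to every definable subset $S\subset M$.

**5.2. Volume.**

**Proposition 5.2.** *A definable set $S\subset M$ of dimension at most $d$ has finite $d$-dimensional Hausdorff measure with respect to $d_S$.*

*Proof.* Choose a definable section of $\pi$ over $S$, with values in finitely many charts. Its image is a bounded definable set of dimension at most $d$. It is therefore a finite union of $C^1$ cells, each of finite $d$-dimensional measure. By Proposition 4.5, $\pi$ is Lipschitz from the inner metric of each cell to $d_S$. $\square$

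**5.3. Diameter, completion and final arguments.** We must show that the part of a branch near a point has small diameter, although the bubbles there need not be close to one another.

**Lemma 5.3.** *Let $Z$ be a sufficiently small chart lying over $\xi\in\overline M$. If $z^\nu\in Z$ and $\pi(z^\nu)\to\xi$, then $T_i\to\infty$, $q_i\to q_i^\infty$ and $a_0\to0$.*

*Proof.* Choose $c\in(0,\varepsilon_0)$ smaller than the energy of every non-flat $A_i^\infty$. Choose closed balls $B_i$ about the $q_i^\infty$ such that $e_\xi(B_i\setminus\{q_i^\infty\})<c$. Take the chart so small that the region enclosed by the $i$-th neck lies in $B_i$, and the pieces with non-flat $A_i^\infty$ keep energy greater than $c$.

We may assume that the coordinates of $z^\nu$ converge. Then $u(z^\nu)$ converges too.

Suppose that some $T_i$ stays bounded. By Lemma 4.2(a), there are two possibilities. The piece $Y_i$ may carry energy greater than $c$, with bounded curvature. Otherwise it has two holes with disjoint limits, each containing energy greater than $c$, and one of these limits misses $q_i^\infty$. In either case $e_\xi(B_i\setminus\{q_i^\infty\})\ge c$, a contradiction.

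So $T_i\to\infty$. Energy then concentrates at $\lim q_i$, which must therefore be $q_i^\infty$.

The connection $A_0^\infty+\lim a_0$ is now gauge equivalent to $A_0^\infty$ over $Y_0$. Both have small coclosed boundary values, so the equivalence is constant on each boundary sphere. By (4.5), $\lim a_0=0$. $\square$

Fix $\xi\in\overline S$. Triangulate $\overline S$ so that $\xi$ is a vertex and $S$ is a union of open simplices. Let $U_r$ be the open star of $\xi$, contracted by the factor $r\in(0,1]$. As $r$ varies, the components of $S\cap U_r$ correspond bijectively under inclusion. They are thus the branches of $S$ at $\xi$, and there are finitely many.

**Proposition 5.4.** *The $d_S$-diameter of each component of $S\cap U_r$ tends to zero with $r$.*

*Proof.* Two points of a component can be joined within it by a polygonal path with a bounded number of segments. These paths form a definable family.

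For small $r$, Corollary 4.4 covers $S\cap U_r$ by finitely many charts as in Lemma 5.3. Lift the paths by a definable section. By cell decomposition, each parameter interval splits into a uniformly bounded number of points and open intervals with the following property. On each open interval the lift $\gamma$ is a $C^1$ path in one chart, and its coordinates and the components of $h$ are monotone.

On each such interval, $\int|\dot\gamma|$ is bounded by a constant, and $\int|\dot h|$ is bounded by a multiple of the oscillation of $h$. By Lemma 5.3, both $\mu$ and this oscillation tend to zero uniformly as $r\to0$. Proposition 4.5 now gives the result. $\square$

*Proof of Theorem 1.1.* The set $S$ is definable, so it has finitely many components. Finitely many sets $U_r$ cover the compact space $\overline S$, and by Proposition 5.4 they can be chosen so that the components of each $S\cap U_r$ have finite diameter. Thus each component of $S$ is covered by finitely many open sets of finite diameter. Being connected, it has finite diameter.

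The points at which $S$ has dimension $d$ form a definable set of dimension at most $d$, to which Proposition 5.2 applies. Taking $d$ to be the dimension of the regular irreducible locus, and using Lemma 2.1, gives the last assertion. $\square$

*Proof of Theorem 1.2.* By Lemma 2.2, the inclusion extends to a continuous map $\widehat S\to\overline S$.

Every sequence in $S$ has a subsequence which converges to some $\xi\in\overline S$ within one branch. By Proposition 5.4, all sequences converging to $\xi$ within a given branch are Cauchy and have the same limit in $\widehat S$. Hence $\widehat S$ is compact, the map is onto, and the branches at $\xi$ map onto the fibre over $\xi$.

A path which joins points of $U_{r/2}$ lying in different branches must leave $U_r$. By Lemma 2.2, its length is bounded below by a positive constant. So different branches give different points of $\widehat S$. Finally, a continuous bijection between compact Hausdorff spaces is a homeomorphism. $\square$
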